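\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\DeclareMathOperator{\divv}{div}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}

\title{Global regularity and long-time behavior of large solutions to the 2D compressible Navier--Stokes equations with constant viscosities and stiff pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Results on the long-time behavior of large viscous compressible flows usually assume that a global classical solution exists and that its density stays bounded. We prove both properties on the two-dimensional torus when the pressure law is stiff. The viscosities are arbitrary physical constants, and no symmetry is imposed.
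\begin{itemize}
\item For a class of fixed pressure laws with doubly exponential growth, \emph{every} smooth initial datum with positive density generates a global classical solution whose density is bounded uniformly in time. Only the growth at infinity matters, so the law may coincide with $\rho^\gamma$ on any prescribed bounded range.
\item For $P=\rho^\gamma$ and $\rho_0\le1$, the same holds for arbitrarily large velocities once $\gamma$ exceeds a threshold that is explicit in terms of the data.
\item In both cases the density stays away from zero, and the solution converges to equilibrium uniformly and exponentially fast.
\end{itemize}
The proof is an iteration over density levels. It shows that the energy carried by high pressures and short time scales is halved each time the level is raised slightly.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

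Consider the barotropic compressible Navier--Stokes equations on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$:
\begin{align}\label{NS}
\begin{cases}
\rho_t+\divv(\rho\bu)=0,\\
(\rho\bu)_t+\divv(\rho\bu\otimes\bu)-\mu\Delta\bu-(\mu+\lambda)\nabla\divv\bu+\nabla P(\rho)=0,\\
(\rho,\bu)|_{t=0}=(\rho_0,\bu_0).
\end{cases}
\end{align}
The unknowns are the density $\rho$ and the velocity $\bu$. The viscosities are constants, and we always assume
\begin{align}\label{basic}
\mu>0,\quad \mu+\lambda\ge0,\qquad P\in C^1([0,\infty))\cap C^\infty((0,\infty)),\quad P(0)\ge0,\quad P'>0\ \text{on }(0,\infty).
\end{align}

In one space dimension, large smooth data give global smooth solutions; see Kazhikhov--Shelukhin \cite{KS}. In higher dimensions, large data give global weak solutions, by Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP}. Global regularity is known near equilibrium (Matsumura--Nishida \cite{MN}) and for small energy (Huang--Li--Xin \cite{HLX} and Li--Xin \cite{LX}, building on Hoff \cite{Hoff}). In two dimensions, scaling-invariant smallness conditions were found recently in \cite{LuS,WW,XZ}.

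For large data, the central issue is the upper bound of the density. Desjardins \cite{Des} showed that in two dimensions this bound controls the regularity; see Sun--Zhang \cite{SZ} for strong solutions and Sun--Wang--Zhang \cite{SWZ} for three dimensions. Wu--Zhong \cite{WZ}, improving on He--Huang--Wang \cite{HHW}, proved that it also controls the long-time behavior. They showed that when $2\mu>\lambda$, a global classical solution in $\mathbb R^3$ that starts away from vacuum and satisfies
\begin{align}\label{hyp}
\sup_{t\ge0}\|\rho(t)\|_{L^\infty}\le M
\end{align}
stays away from vacuum and relaxes to equilibrium.

These theorems leave open when the assumed solution exists and when \eqref{hyp} holds. In three dimensions the density can become infinite in finite time, as shown by Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}. In two dimensions the question is a long-standing open problem.

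The positive answers known to us for general large two-dimensional data rely on the bulk viscosity. Vaigant--Kazhikhov \cite{VK} obtained global regularity when $\lambda=\rho^\beta$ with $\beta>3$, and Huang--Li \cite{HL} reached $\beta>4/3$; see also the recent preprints \cite{FHL,LeS}. Danchin--Mucha \cite{DM1,DM2} treated a constant $\lambda$ that is large in terms of the data.

In this paper the viscosities are constant and arbitrary. We show that a sufficiently stiff pressure law by itself yields global regularity and \eqref{hyp} for all large data.

\subsection{Main results}

We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb T^2)$, $\bar f=\int f\dd\bx$ for the mean over $\mathbb T^2$, $\dot f=f_t+\bu\cdot\nabla f$ for the material derivative, and $\nu=2\mu+\lambda$. The initial data satisfy
\begin{align}\label{data}
(\rho_0,\bu_0)\in H^3(\mathbb T^2),\qquad \inf\rho_0>0.
\end{align}
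The corresponding equilibrium is $\tilde\rho=\int\rho_0\dd\bx$, $\tilde\bu=\tilde\rho^{-1}\int\rho_0\bu_0\dd\bx$. A \emph{classical solution} on $[0,T]$ is a solution with
\begin{align*}
(\rho,\bu)\in C([0,T];H^3),\qquad \bu\in L^2(0,T;H^4),\qquad \rho>0 .
\end{align*}
We measure stiffness by the local adiabatic exponent
\begin{align*}
\gamma(\rho)=\frac{\rho P'(\rho)}{P(\rho)},
\end{align*}
which is the constant $\gamma$ when $P=\rho^\gamma$.

In the first theorem the system is fixed and the data are arbitrary.

\begin{Theorem}\label{thm1}
Assume \eqref{basic}. Suppose that for some $k,\rho_*\ge1$,
\begin{align}\label{stiff}
\gamma(\rho)>1\ \text{ and }\ 0\le\rho\gamma'(\rho)\le k\gamma(\rho)\ln\gamma(\rho)\ \text{ for }\rho\ge\rho_*,\qquad
\limsup_{\rho\to\infty}\frac{\ln\gamma(\rho)}{\rho^{2/3}}=\infty .
\end{align}
Then for all data satisfying \eqref{data}, problem \eqref{NS} has a unique global classical solution, and this solution satisfies \eqref{hyp} for some $M<\infty$.
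\end{Theorem}

\begin{Remark}
Condition \eqref{stiff} holds for $P=\exp(\exp(\rho^\alpha))$ with any $\alpha>2/3$, and it concerns large densities only. For every $\gamma>1$ it therefore covers $P=\rho^\gamma+\varepsilon\exp(e^\rho)$ with any $\varepsilon>0$. It also covers laws that equal $\rho^\gamma$ on an arbitrarily long interval $[0,N]$. To our knowledge, global regularity for all large data without symmetry was not previously known for any pressure law in the multidimensional system with constant viscosities.
\end{Remark}

The second theorem concerns the isentropic law.

\begin{Theorem}\label{thm2}
Let $\mu>0$, $\mu+\lambda\ge0$ and $P=\rho^\gamma$. There is $C_0=C_0(\mu,\lambda)$ with the following property. Let the data satisfy \eqref{data} and $\rho_0\le1$, and put $K_0=\|\sqrt{\rho_0}\bu_0\|_2$. If
\begin{align}\label{gam}
\gamma\ge\exp\big(C_0(1+K_0^{4/3})\big)+\|\nabla\bu_0\|_2+\tilde\rho^{-1},
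\end{align}
then \eqref{NS} has a unique global classical solution, and
\begin{align}\label{cap}
\sup_{t\ge0}\|\rho(t)\|_\infty\le1+C_0(1+K_0)(\ln\gamma)^{-3/4}.
\end{align}
\end{Theorem}

\begin{Remark}
These flows need not be nearly incompressible. Neither $\divv\bu_0$ nor the oscillation of $\rho_0$ is small, and where $\rho<1$ the pressure is almost negligible. The limit $\gamma\to\infty$ is the congestion model derived for weak solutions by Lions--Masmoudi \cite{LM}. Theorem \ref{thm2} shows that in two dimensions the approximating flows are globally smooth, and that they satisfy the constraint $\rho\le1$ up to an error that vanishes uniformly in space and time.
\end{Remark}

The third theorem describes these solutions for large time.

\begin{Theorem}\label{thm3}
For each solution given by Theorem \ref{thm1} or Theorem \ref{thm2}, there are $c,C>0$ such that for all $t\ge0$,
\begin{align*}
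\inf_{\bx}\rho(\bx,t)\ge c,\qquad \|\rho(t)-\tilde\rho\|_\infty+\|\bu(t)-\tilde\bu\|_\infty\le Ce^{-ct}.
\end{align*}
\end{Theorem}

\begin{Remark}
The new ingredient is the upper bound of the density, and it does not depend on $\inf\rho_0$. The passage from this bound to regularity and decay uses known methods. We do not settle the problem for one fixed power law and all data: in \eqref{gam} the exponent depends on the data, and \eqref{stiff} requires much faster growth than any power.
\end{Remark}

\subsection{Strategy of the proofs}

After rescaling, we must show that a density that starts below $1$ cannot reach $2$, given that $\gamma(\rho)\ge\Gamma\gg1$ on $[1,2]$. To a level $a\in[1,2]$ we attach the pressure $P(a)$, the speed $\sqrt{P(a)}$ and the time scale $1/P(a)$. Let $\HH(a)$ measure the potential energy above this pressure, the kinetic energy above this speed, and the dissipation within this time scale; see \eqref{H}. The main estimate is
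\begin{align}\label{idea}
\HH(a)\le\eta\quad\Longrightarrow\quad\HH(a+\theta)\le\eta/2,\qquad\theta\approx\sqrt\eta\,(\ln\Gamma)^{-3/4}.
\end{align}
The logarithm is what allows large energy. Without it the argument would give only a small-energy theorem.

To prove \eqref{idea} at a time $t_0$, note that the pressure doubles at least of the order of $\theta\Gamma$ times between the levels $a$ and $a+\theta$. So there is an intermediate level $b$ near which little potential energy is stored at time $t_0$, and on whose time scale little energy is dissipated.

Now take a particle whose density comes close to $b$ shortly before $t_0$. Either its pressure is still high at time $t_0$, or its pressure has dropped by a power of $\Gamma$. The first case costs stored energy. The second costs dissipation, with an extra factor $(\ln\Gamma)^2$. Hence such particles have small total mass.

On the other hand, the time integral of the pressure along a particle path is controlled by $\psi=\Delta^{-1}\divv(\rho\bu)$, which in two dimensions is almost bounded by the energy. The high pressures are therefore small in $L^1_{t,\bx}$. A relative energy estimate against a smoothed, frozen velocity then gives \eqref{idea}. After iteration, $\HH$ is so small that crude higher-order bounds suffice for a pointwise estimate.

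The equation for $\psi$ along particle paths and the use of its commutator go back to \cite{Des,Lions,VK}. The estimates on $\dot\bu$ are due to Hoff \cite{Hoff}. The iteration over levels is in the spirit of De Giorgi, and the choice of a good scale is a form of Widman's hole filling \cite{Wid}. Regularity for a data-dependent exponent near criticality appears, for a different equation, in Coti Zelati--Vicol \cite{CV}.

\subsection{Structure of the paper}

Section \ref{sec2} contains the standard tools. Section \ref{sec3} proves the a priori bound on the density. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec4}, and Theorem \ref{thm3} in Section \ref{sec5}.

\section{Preliminaries}\label{sec2}

The following local theory is classical; see \cite{MN,Valli}.

\begin{Lemma}\label{local}
Under \eqref{basic} and \eqref{data}, problem \eqref{NS} has a unique classical solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\|(\rho,\bu)(t)\|_{H^3}+\|1/\rho(t)\|_\infty$ is unbounded on $[0,T^*)$.
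\end{Lemma}

Passing to the frame that moves with velocity $\tilde\bu$ does not increase $K_0$ and does not change $\nabla\bu_0$. We therefore assume from now on that $\int\rho\bu\dd\bx=0$. By the Poincar\'e inequality,
\begin{align}\label{mean}
\int\rho f\dd\bx=0\quad\Longrightarrow\quad|\bar f|\le C\tilde\rho^{-1}\|\rho\|_\infty\|\nabla f\|_2 .
\end{align}

Define the potential energy and its truncation at a level $a>0$ by
\begin{align*}
G(\rho)=\rho\int_{\tilde\rho}^\rho\frac{P(s)-P(\tilde\rho)}{s^2}\dd s,\qquad
G_a(\rho)=\rho\int_0^\rho\frac{(P(s)-P(a))_+}{s^2}\dd s .
\end{align*}
The function $G_a(\rho)$ is nondecreasing in $\rho$ and nonincreasing in $a$, and $0\le G_a\le G$ for $a\ge\tilde\rho$. Classical solutions satisfy
\begin{gather}
\frac{\mathrm d}{\mathrm dt}\int\Big(\frac12\rho|\bu|^2+G(\rho)\Big)\dd\bx+\mu\|\nabla\bu\|_2^2+(\mu+\lambda)\|\divv\bu\|_2^2=0,\label{energy}\\
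\frac{\mathrm d}{\mathrm dt}\int G_a(\rho)\dd\bx=-\int(P-P(a))_+\divv\bu\dd\bx.\label{Ga}
\end{gather}

\begin{Lemma}\label{pot}
If $\rho\ge a$ and $\gamma(\cdot)$ is nondecreasing on $[a,\rho]$, then
\begin{align}\label{potineq}
P(\rho)\le2P(a)+2\gamma(\rho)G_a(\rho),\qquad G_a(\rho)\le\frac{\rho P(\rho)}{a\gamma(a)} .
\end{align}
\end{Lemma}
\begin{proof}
We have $P(s)/s^2=P'(s)/(s\gamma(s))$, which gives the second inequality. For the first, we may assume $P(\rho)>2P(a)$. Restrict the integral defining $G_a$ to the set where $P(s)\ge2P(a)$. There $P(s)-P(a)\ge P(s)/2$, so $G_a(\rho)\ge(P(\rho)-2P(a))/(2\gamma(\rho))$.
\end{proof}

Let $S_h=e^{h^2\Delta}$ and $\RR_{ij}=\partial_i\partial_j\Delta^{-1}$, where $\Delta^{-1}$ takes values in functions of mean zero.

\begin{Lemma}\label{heat}
For $0<h\le\ell\le1$,
\begin{gather}
\|S_hf\|_\infty\le Ch^{-1}\|f\|_2,\qquad\|S_hf\|_\infty+\|S_h\RR_{ij}f\|_\infty\le Ch^{-2}\|f\|_1,\label{h1}\\
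\|f-S_hf\|_2\le Ch\|\nabla f\|_2,\qquad\|f-S_hf\|_\infty\le Ch^{1/2}\|\nabla f\|_4,\label{h2}\\
\|(S_h-S_\ell)f\|_\infty\le C\ln^{1/2}(e\ell/h)\|\nabla f\|_2,\qquad\|S_hf-\bar f\|_\infty\le C\ln^{1/2}(e/h)\|\nabla f\|_2,\label{h3}\\
\|(I-S_\ell)\Delta^{-1}\divv\mathbf f\|_\infty\le C\ell\|\mathbf f\|_\infty.\label{h4}
\end{gather}
\end{Lemma}
\begin{proof}
The second bound in \eqref{h2} follows from Morrey's inequality. For \eqref{h4}, write the operator as $-\int_0^{\ell^2}e^{s\Delta}\divv\,\mathrm ds$ and use $\|\nabla e^{s\Delta}\|_{L^\infty\to L^\infty}\le Cs^{-1/2}$. The others follow by expanding in Fourier series. In \eqref{h3} one uses Cauchy--Schwarz and $\sum_{1/\ell\le|n|\le1/h}|n|^{-2}\le C\ln(e\ell/h)$, where $n\in\mathbb Z^2$.
\end{proof}

With summation over repeated indices, put
\begin{align*}
\psi=\Delta^{-1}\divv(\rho\bu),\qquad\CC=u^i\RR_{ij}(\rho u^j)-\RR_{ij}(\rho u^iu^j).
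\end{align*}
Applying $\Delta^{-1}\divv$ to the momentum equation gives
\begin{align}\label{psit}
\psi_t=\nu\divv\bu-P+\bar P-\RR_{ij}(\rho u^iu^j).
\end{align}
Since $\dot\rho=-\rho\divv\bu$, this can be rewritten as
\begin{align}\label{path}
P+\nu\dot\rho/\rho=\bar P+\CC-\dot\psi .
\end{align}

\begin{Lemma}\label{comm}
If $\rho\le2$ and $0<h\le1$, then
\begin{align}\label{commineq}
\|\CC\|_2\le C\|\nabla\bu\|_2\|\rho\bu\|_2,\qquad\|\CC\|_\infty\le C\ln(e/h)\|\bu\|_\infty^2+Ch\|\nabla\bu\|_4^2 .
\end{align}
\end{Lemma}
\begin{proof}
The first bound follows from the Coifman--Rochberg--Weiss inequality \cite{CRW}, namely $\|[f,\RR_{ij}]\|_{L^2\to L^2}\le C\|f\|_{BMO}$, and from $\|f\|_{BMO}\le C\|\nabla f\|_2$. For the second, the size of the kernel of $\RR_{ij}$ gives
\[
|\CC(\bx)|\le C\int\frac{|\bu(\bx)-\bu(\by)|\,|\bu(\by)|}{|\bx-\by|^2}\dd\by .
\]
The region $|\bx-\by|>h$ contributes at most $C\ln(e/h)\|\bu\|_\infty^2$. By Morrey's inequality, the rest contributes at most $Ch^{1/2}\|\nabla\bu\|_4\|\bu\|_\infty$.
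\end{proof}

The effective viscous flux $F=\nu\divv\bu-P+\bar P$ and the vorticity $w=\partial_1u^2-\partial_2u^1$ have mean zero and satisfy $\rho\dot\bu=\nabla F+\mu\nabla^\perp w$. Hence, for $1<p<\infty$,
\begin{align}\label{ell}
\|\nabla(F,w)\|_p\le C\|\rho\dot\bu\|_p,\qquad\|\nabla\bu\|_p\le C\big(\|(F,w)\|_p+\|P\|_\infty\big).
\end{align}
We need Hoff's first estimate with explicit dependence on the pressure.

\begin{Lemma}\label{hoff}
Let $\rho\le M$ on $[0,T]$. Put $\Pi=1+\sup_{s\le M}(P(s)+sP'(s))$ and $D=\int_0^T\|\nabla\bu\|_2^2\dd t$. There is $C=C(\mu,\lambda,M)$ such that for $t\le T$,
\begin{align*}
\|\nabla\bu(t)\|_2^2+\int_{(t-1)_+}^t\big(\|\sqrt\rho\dot\bu\|_2^2+\|\nabla\bu\|_4^2\big)\dd s\le Ce^{CD}\big(\|\nabla\bu_0\|_2^2+\Pi^4\big).
\end{align*}
\end{Lemma}
\begin{proof}
Multiply the momentum equation by $\dot\bu$ and use
\[
-\int\dot\bu\cdot\nabla P\dd\bx=\frac{\mathrm d}{\mathrm dt}\int P\divv\bu\dd\bx+\int\big((\rho P'-P)(\divv\bu)^2+P\partial_iu^j\partial_ju^i\big)\dd\bx .
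\]
For $C'$ large, the function
\[
B=\frac\mu2\|\nabla\bu\|_2^2+\frac{\mu+\lambda}2\|\divv\bu\|_2^2-\int P\divv\bu\dd\bx+C'\Pi^2
\]
is comparable to $\|\nabla\bu\|_2^2+\Pi^2$, and $B'+\|\sqrt\rho\dot\bu\|_2^2\le C\|\nabla\bu\|_3^3+C\Pi\|\nabla\bu\|_2^2$. By \eqref{ell} and the Gagliardo--Nirenberg inequality,
\[
\|\nabla\bu\|_3^3\le C(\|\nabla\bu\|_2^2+\Pi^2)\|\sqrt\rho\dot\bu\|_2+C\Pi^3,\qquad\|\nabla\bu\|_4\le C(\|\sqrt\rho\dot\bu\|_2+\Pi).
\]
Thus $B'+\frac12\|\sqrt\rho\dot\bu\|_2^2\le C\|\nabla\bu\|_2^2B+C\Pi^4$. If $t\le2$, apply Gronwall's inequality from time $0$. Otherwise apply it from a time in $[t-2,t-1]$ at which $\|\nabla\bu\|_2^2\le D$.
\end{proof}

The next criterion is known for power laws \cite{Des,SZ}. We recall the argument, following \cite{HLX}, because our pressure is more general.

\begin{Lemma}\label{cont}
If $\rho\le M$ on $[0,T^*)$, then $T^*=\infty$ and
\begin{align}\label{unif}
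\sup_{t\ge0}\Big(\|\nabla\bu(t)\|_4+\int_t^{t+1}\|\nabla F\|_4^2\dd s\Big)<\infty .
\end{align}
\end{Lemma}
\begin{proof}
By \eqref{energy} and Lemma \ref{hoff}, $\|\nabla\bu\|_2$ is bounded, and so are the integrals of $\|\sqrt\rho\dot\bu\|_2^2$ over unit time intervals. Hoff's second estimate (\cite{Hoff}; see also \cite[Section 3]{HLX}) uses only that $P$ and $\rho P'$ are bounded. Together with \eqref{ell} it gives
\[
\frac{\mathrm d}{\mathrm dt}\|\sqrt\rho\dot\bu\|_2^2+\mu\|\nabla\dot\bu\|_2^2\le C\|\nabla\bu\|_4^4+C\|\nabla\bu\|_2^2\le C\big(1+\|\sqrt\rho\dot\bu\|_2^2\big).
\]
So $\|\sqrt\rho\dot\bu\|_2$ and the integrals of $\|\nabla\dot\bu\|_2^2$ over unit intervals are bounded as well. Since $\int\rho\dot\bu\dd\bx=0$, \eqref{mean} and \eqref{ell} give $\|(F,w)\|_{W^{1,4}}\le C\|\nabla\dot\bu\|_2$. This proves the bounds \eqref{unif} on $[0,T^*)$.

Suppose $T^*<\infty$. Then $\divv\bu\in L^1(0,T^*;L^\infty)$, so $\rho$ is bounded below. The continuity equation, elliptic regularity and the Beale--Kato--Majda inequality give
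\begin{gather*}
\frac{\mathrm d}{\mathrm dt}\|\nabla\rho\|_4\le C\|\nabla\bu\|_\infty\|\nabla\rho\|_4+C\|\nabla^2\bu\|_4,\qquad\|\nabla^2\bu\|_4\le C(\|\nabla\dot\bu\|_2+\|\nabla\rho\|_4),\\
\|\nabla\bu\|_\infty\le C\big(1+\|(\divv\bu,w)\|_\infty\big)\ln(e+\|\nabla^2\bu\|_4).
\end{gather*}
Hence $y=\ln(e+\|\nabla\rho\|_4)$ satisfies $y'\le C(1+\|\nabla\dot\bu\|_2^2)y$. It follows that $\nabla\rho\in L^\infty_tL^4$, $\bu\in L^\infty_tH^2$ and $\nabla\bu\in L^2_tL^\infty$ on $(0,T^*)$.

For $n=2,3$ the usual commutator estimate gives
\[
\frac{\mathrm d}{\mathrm dt}\|\rho\|_{H^n}\le C\|\nabla\bu\|_\infty\|\rho\|_{H^n}+C\|\nabla\bu\|_{H^n}.
\]
Since $\|\nabla\bu\|_{H^2}\le C(\|\nabla\dot\bu\|_2+\|\rho\|_{H^2})$, the case $n=2$ bounds $\|\rho\|_{H^2}$.

Finally, let $\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\divv$. Apply $\nabla^2$ to $\bu_t-\rho^{-1}\mathcal L\bu=-\bu\cdot\nabla\bu-\rho^{-1}\nabla P$ and test with $-\mathcal L\nabla^2\bu$. For every $\delta>0$ we have $\|[\nabla^2,\rho^{-1}]\mathcal L\bu\|_2\le\delta\|\bu\|_{H^4}+C_\delta\|\bu\|_{H^3}$. We obtain, for some $Y$ comparable to $\|\nabla^3\bu\|_2^2$,
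\[
Y'+c\|\nabla^4\bu\|_2^2\le C(1+Y+\|\rho\|_{H^3}^2).
\]
Combined with the case $n=3$, this bounds $\|(\rho,\bu)\|_{H^3}$ and contradicts Lemma \ref{local}.
\end{proof}

\section{A priori estimates}\label{sec3}

Fix $K\ge1$. Let $\Gamma$ be a large parameter and put $L=\ln\Gamma$. In this section the pressure satisfies \eqref{basic} and
\begin{align}\label{AP}
\Gamma\le\gamma(s)\le\Gamma^K\ \text{ and }\ 0\le\gamma'(s)\le\Gamma^{1/2}\gamma(s)\ \text{ on }[1,2],\qquad P(1)\ge1,\qquad\sup_{s\le2}\big(P(s)+sP'(s)\big)\le e^{\Gamma^K}.
\end{align}
We consider a classical solution on $[0,T]$, with zero total momentum, such that
\begin{gather}
\rho_0\le1,\qquad\tilde\rho\ge\Gamma^{-1},\qquad\|\nabla\bu_0\|_2\le\Gamma,\qquad\rho\le2\ \text{ on }\mathbb T^2\times[0,T],\label{AD}\\
\sup_{t\le T}\int P\dd\bx\le\Gamma^K,\qquad\sup_{t\le T}\int\big(\rho|\bu|^2+G_1(\rho)\big)\dd\bx+\int_0^T\|\nabla\bu\|_2^2\dd t\le E,\label{AE}
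\end{gather}
where $E\ge1$.

\begin{Proposition}\label{main}
There are $C_*\ge1$ and $\Gamma_0$, depending only on $\mu,\lambda,K$, with the following property. If \eqref{AP}--\eqref{AE} hold, $\Gamma\ge\Gamma_0$ and $C_*\sqrt E\,L^{-3/4}\le\frac12$, then
\begin{align*}
\rho\le1+C_*\sqrt E\,L^{-3/4}\qquad\text{on }\mathbb T^2\times[0,T].
\end{align*}
\end{Proposition}

Throughout the section, $C$ depends only on $\mu,\lambda,K$, and $\Gamma$ is taken sufficiently large. We assume $E\le L^2$, which follows from the hypotheses of the proposition.

Since $(\ln P)'\ge\Gamma/2$ on $[1,2]$,
\begin{align}\label{gap}
P(b)\ge e^{\sqrt\Gamma}P(a)\ge e^{\sqrt\Gamma}\qquad\text{whenever }1\le a<b\le2\text{ and }b-a\ge L^{-4}.
\end{align}
We will often use that $e^{\sqrt\Gamma}$ dominates every fixed power of $e^{L^2}$, and that $e^{L^2}=\Gamma^L$ dominates every fixed power of $\Gamma$. Also, by \eqref{mean},
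\begin{align}\label{ubar}
|\bar\bu|\le C\Gamma\|\nabla\bu\|_2 .
\end{align}

For $a\in[1,2]$ define
\begin{align}\label{H}
\HH(a)=\sup_{t\le T}\bigg\{\int\Big(\rho\big(|\bu|-\sqrt{P(a)}\big)_+^2+G_a(\rho)\Big)(t)\dd\bx+\int_{(t-1/P(a))_+}^t\|\nabla\bu\|_2^2\dd s\bigg\}.
\end{align}
This function is nonincreasing, and $\HH(1)\le E$.

We first bound the time integral of the pressure along a particle path.

\begin{Lemma}\label{impulse}
Let $1\le a<b\le2$, $b-a\ge L^{-4}$ and $\HH(a)\le\eta$. Put $\tau=1/P(b)$ and $\ell=(\Gamma^{K+2}\tau)^{1/2}$, and let $0<h\le\ell$. There is a function $\psi_h$ with
\begin{align}\label{psih}
\|\psi_h(t)\|_2\le Ch\sqrt\eta,\qquad\|\psi_h(t)\|_\infty\le Ch^{1/2}\|\bu(t)\|_4,
\end{align}
such that along every particle path, and for every $J=[t',t_0]\subset[0,T]$ of length at most $\tau$,
\begin{align}\label{imp}
\int_JP\dd t+\nu\ln\frac{\rho(t_0)}{\rho(t')}\le\frac C\Gamma+C\Big(\eta\ln\frac{e\ell}h\Big)^{1/2}+|\psi_h(t_0)|+|\psi_h(t')|+\int_J\Big(|\CC|+\frac{CL}\ell|\bu|\Big)\dd t .
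\end{align}
\end{Lemma}
\begin{proof}
Let $U=\sqrt{P(a)}$. By \eqref{gap}, $\tau\le U^2\tau\le e^{-\sqrt\Gamma}$. Hence $\ell\le U\ell\le\Gamma^{-1}$ and $\int_J\bar P\dd t\le\Gamma^{-1}$. We integrate \eqref{path} along the path. It remains to estimate the increment of $\psi=S_\ell\psi+(I-S_\ell)\psi$.

By \eqref{psit}, \eqref{h1} and \eqref{AE},
\[
\int_J\|S_\ell\psi_t\|_\infty\dd t\le C\ell^{-1}\sqrt{\tau E}+C\ell^{-2}\tau(\Gamma^K+E)\le\frac C\Gamma,\qquad\|\nabla S_\ell\psi\|_\infty\le\frac C\ell\|\rho\bu\|_2\le\frac{CL}\ell .
\]
So the increment of $S_\ell\psi$ along the path is at most $C\Gamma^{-1}+CL\ell^{-1}\int_J|\bu|\dd t$ in absolute value.

Next write $\rho\bu=\mathbf f_1+\mathbf f_2$, with $\mathbf f_2=\rho(|\bu|-U)_+\bu/|\bu|$. Then $|\mathbf f_1|\le2U$ and $\|\mathbf f_2\|_2^2\le2\eta$. Put $\psi_h=(I-S_h)\Delta^{-1}\divv\mathbf f_2$, so that \eqref{psih} follows from \eqref{h2}. We have
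\[
(I-S_\ell)\psi=(I-S_\ell)\Delta^{-1}\divv\mathbf f_1+(S_h-S_\ell)\Delta^{-1}\divv\mathbf f_2+\psi_h .
\]
By \eqref{h4} and \eqref{h3}, the first two terms are bounded by $CU\ell$ and $C(\eta\ln(e\ell/h))^{1/2}$ respectively. This proves \eqref{imp}.
\end{proof}

The next lemma is the core of the paper.

\begin{Lemma}\label{halving}
There is $C_1=C_1(\mu,\lambda,K)\ge1$ with the following property. Suppose that
\begin{align}\label{par}
e^{-L^2}\le\eta\le L^2,\qquad\theta\ge\max\big\{C_1\sqrt\eta\,L^{-3/4},\,L^{-3}\big\},\qquad1\le a<a+\theta\le\tfrac32 .
\end{align}
If $\HH(a)\le\eta$, then $\HH(a+\theta)\le\eta/2$.
\end{Lemma}
\begin{proof}
Fix $t_0\in[0,T]$. We estimate the expression defining $\HH(a+\theta)$ at time $t_0$. Put
\[
A=\eta/\theta,\qquad U=\sqrt{P(a)},
\]
so that $\eta\le A\le L^3\eta\le L^5$. The constants $C$ below do not depend on $C_1$.

\medskip
\emph{Step 1. Choice of a good level.} For Borel sets $I\subset[a,2]$ let
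\[
\mathfrak m(I)=\int_{\{\rho(t_0)\in I\}}G_a(\rho(t_0))\dd\bx+\int_{\{t\in[0,t_0):\ (t_0-t)^{-1}\in P(I)\}}\|\nabla\bu\|_2^2\dd t .
\]
This measure has total mass at most $\eta$. By the weak $(1,1)$ maximal inequality, there is $b\in[a+\theta/3,a+2\theta/3]$ such that
\begin{align}\label{max}
\mathfrak m([b-z,b+z])\le CAz\qquad\text{for all }z>0 .
\end{align}
Set $g=\gamma(b)\in[\Gamma,\Gamma^K]$, $\tau=1/P(b)$ and $J=[(t_0-\tau)_+,t_0]$. By \eqref{gap},
\begin{align}\label{sep}
\tau\le U^2\tau\le e^{-\sqrt\Gamma},\qquad\tau P(a+\theta)\ge e^{\sqrt\Gamma}.
\end{align}

The interval $|s-b|\le2L^2/g$ lies in $[a+\theta/4,a+\theta]\subset[1,\frac32]$. On it, \eqref{AP} gives $|\ln(\gamma(s)/g)|\le2L^2\Gamma^{-1/2}$, and hence $g/2\le(\ln P)'\le2g$. Therefore
\begin{align}\label{near}
e^{j/2}\le\tau P(b+j/g),\qquad e^{-2j}\le\tau P(b-j/g)\le e^{-j/2}\qquad(0\le j\le2L^2).
\end{align}
By \eqref{potineq} and \eqref{gap}, we also have
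\begin{align}\label{Glow}
G_a(s)\ge\frac{P(s)}{8g}\qquad\text{for }|s-b|\le2L^2/g .
\end{align}

Let $n=\lfloor L^2\rfloor$ and $1\le j\le n$. By \eqref{near}, the times with $\tau e^{-j}\le t_0-t\le\tau$ correspond to levels in $[b,b+2j/g]$. So \eqref{max} gives
\begin{align}\label{diss}
\int_{J\cap\{t_0-t\ge\tau e^{-j}\}}\|\nabla\bu\|_2^2\dd t\le\frac{CAj}g .
\end{align}
Split $J$ at the times $t_0-\tau e^{-j}$ and apply Cauchy--Schwarz on each piece. On the last piece use $\HH(a)\le\eta$ and $e^{-n}\le1/g$. The result is
\begin{align}\label{L1}
\int_J\|\nabla\bu\|_2\dd t\le C\sum_{j=1}^n\Big(\frac{\tau e^{-j}Aj}g\Big)^{1/2}+(\tau e^{-n}\eta)^{1/2}\le C\Big(\frac{A\tau}g\Big)^{1/2}.
\end{align}

\emph{Step 2. Few particles reach high pressure.} Let $X(\by,t)$ be the flow of $\bu$ with $X(\by,t_0)=\by$, and let $\mathrm d\varpi=\rho(\by,t_0)\dd\by$. Conservation of mass gives $\int f(X(\by,t))\dd\varpi=\int\rho(t)f\dd\bx$. Define
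\[
b_1=b-\frac L{10g},\qquad b_2=b-\frac L{5g},\qquad\Omega=\Big\{\by:\ \max_{t\in J}\rho(X(\by,t),t)\ge b_1\Big\}.
\]
By \eqref{near}, $\tau P(b_1)\le\Gamma^{-1/20}$ and $\tau P(b_2)\ge\Gamma^{-2/5}$. We claim that
\begin{align}\label{few}
\varpi(\Omega)\le C\sigma,\qquad\text{where }\sigma=\frac{gA\tau}{L^2}.
\end{align}

Let $\Theta(\by)=\int_J|\divv\bu|(X(\by,t),t)\dd t$. By Minkowski's inequality and \eqref{L1},
\begin{align}\label{Theta}
\|\Theta\|_{L^2(\varpi)}\le C(A\tau/g)^{1/2}.
\end{align}
Since $\rho\le2$, the density of the particle $\by$ varies by at most $2\Theta(\by)$ during $J$. Hence
\[
\Omega\subset\{\Theta\ge L/(20g)\}\cup\{\rho(t_0)\ge b_2\}.
\]
By \eqref{Theta} and Chebyshev's inequality, the first set has $\varpi$-measure at most $C\sigma$.

Split the second set at the level $b_3=b+L^2/g$. Below $b_3$ we use \eqref{max}, and above it we use $\HH(a)\le\eta$. With \eqref{near} and \eqref{Glow}, this gives
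\[
\varpi\{\rho(t_0)\ge b_2\}\le\frac{CAL^2/g}{G_a(b_2)}+\frac{2\eta}{G_a(b_3)}\le C\Gamma^{2/5}L^2A\tau+Cg\eta\tau e^{-L^2/2}\le C\sigma .
\]
This proves \eqref{few}.

\medskip
\emph{Step 3. The high pressures are small in $L^1$.} We show that
\begin{align}\label{Q}
Q:=\int_J\int_{\{\rho\ge b_1\}}P\dd\bx\dd t\le CgA\tau\kappa,\qquad\text{where }\kappa=\sqrt\eta\,L^{-3/2}+\Gamma^{-1/2}.
\end{align}
Since $b_1\ge1$, we have $Q\le\int_\Omega\int_JP(\rho(X(\by,t),t))\dd t\dd\varpi$. Apply Lemma \ref{impulse} with $h=\sqrt\sigma$, which is allowed because $\sigma\le\Gamma^KL^3\tau\le\ell^2$. We integrate \eqref{imp} over $\Omega$ with respect to $\varpi$ and estimate each term.

Since $\sigma\ge\eta\tau$, we have $\ln(e\ell/h)\le CL+\ln_+(1/\eta)$. Considering the cases $\eta\ge\Gamma^{-2}$ and $\eta<\Gamma^{-2}$ separately, we find $\eta\ln_+(1/\eta)\le2L\eta+\Gamma^{-1}$. So the first two terms on the right of \eqref{imp} contribute at most
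\[
C\sigma\big(\sqrt{\eta L}+\Gamma^{-1/2}\big).
\]
By Cauchy--Schwarz, \eqref{few} and \eqref{psih}, the terms with $\psi_h$ contribute at most $C\sqrt\sigma\,h\sqrt\eta=C\sigma\sqrt\eta$.

The logarithm on the left of \eqref{imp} is bounded in absolute value by $\Theta$. Moreover $\|\CC\|_2\le CL\|\nabla\bu\|_2$ by \eqref{commineq}. By \eqref{L1} and \eqref{Theta}, these two terms contribute at most
\[
C\sqrt\sigma\,L\,(A\tau/g)^{1/2}=CA\tau .
\]
Finally, we use $|\bu|\le U+(|\bu|-U)_+$, \eqref{sep} and $g\le\Gamma^K$. The last term contributes at most
\[
CL\ell^{-1}\tau\big(U\sigma+\sqrt{\sigma\eta}\big)\le C\sigma\Gamma^{-1}+CA\tau .
\]
Adding these bounds gives \eqref{Q}.

\medskip
\emph{Step 4. A comparison velocity.} We choose a time $t_1\in J$ such that
\begin{align}\label{t1}
\|\nabla\bu(t_1)\|_2^2\le\frac{CA}{g\tau},\qquad\int G_{b_1}(\rho(t_1))\dd\bx\le CA\kappa .
\end{align}
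Suppose first that $t_0\ge\tau$. By \eqref{potineq}, $G_{b_1}(\rho)\le Cg^{-1}P\mathbf 1_{\{\rho\ge b_1\}}$. Hence \eqref{diss} with $j=1$, \eqref{Q} and Chebyshev's inequality provide such a time in $[t_0-\tau,t_0-\tau/e]$. If $t_0<\tau$, take $t_1=0$. Then \eqref{t1} holds because $\rho_0\le1$ and, by \eqref{sep}, $\Gamma^2\le A/(g\tau)$. In both cases \eqref{sep} shows that
\begin{align}\label{window}
t_1\le\big(t_0-1/P(a+\theta)\big)_+ .
\end{align}

Let $\varepsilon\in(0,1)$ be a constant to be fixed. For $\Gamma$ large in terms of $\varepsilon$, the number $r=(\varepsilon\theta g\tau)^{1/2}$ lies in $[\sqrt\tau,1]$. Define the time-independent field $\bv=S_r\bu(t_1)$. By Lemma \ref{heat} and \eqref{t1},
\begin{align}\label{v}
\int\rho|\bu-\bv|^2(t_1)\dd\bx\le C\varepsilon\eta,\qquad\|\nabla\bv\|_2\le C\Big(\frac A{g\tau}\Big)^{1/2},\qquad\|\nabla\bv\|_\infty\le\frac{C\sqrt\eta}{\sqrt\varepsilon\,\theta g\tau}.
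\end{align}
By \eqref{AP}, $\ln(e/r)\le C\Gamma^K$. Hence \eqref{h3}, \eqref{ubar} and \eqref{sep} give
\begin{align}\label{vinf}
\|\bv\|_\infty\le C\Gamma^K\|\nabla\bu(t_1)\|_2\le C\Gamma^K\tau^{-1/2}\le\sqrt{P(a+\theta)} .
\end{align}

\emph{Step 5. The relative energy.} Write $P=P^\flat+P^\sharp$, where $P^\flat=\min\{P,P(b_1)\}$ and $P^\sharp=(P-P(b_1))_+$. Put
\[
\mathcal E(t)=\int\Big(\frac12\rho|\bu-\bv|^2+G_{b_1}(\rho)\Big)\dd\bx,\qquad Z=\sup_{[t_1,t_0]}\mathcal E+\int_{t_1}^{t_0}\|\nabla\bu\|_2^2\dd t .
\]
Multiply the momentum equation by $\bu-\bv$ and add \eqref{Ga} at the level $b_1$. This gives
\begin{align*}
\mathcal E'+\mu\|\nabla\bu\|_2^2\le{}&C\|\nabla\bu\|_2\|\nabla\bv\|_2+\int P^\flat\divv(\bu-\bv)\dd\bx\\
&-\int P^\sharp\divv\bv\dd\bx-\int\rho(\bu\cdot\nabla\bv)\cdot(\bu-\bv)\dd\bx .
\end{align*}
Let $I_1,\dots,I_4$ be the integrals over $[t_1,t_0]$ of the absolute values of the four terms on the right. Below, $o(1)$ denotes a quantity that tends to zero as $\Gamma\to\infty$, at a rate depending only on $\mu,\lambda,K,\varepsilon$.

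By \eqref{L1} and \eqref{v}, $I_1\le CA/g=o(1)\eta$.

By \eqref{potineq} and the monotonicity of $\gamma(\cdot)$ and $G_a$, we have $P^\flat\le2P(a)+2gG_a(\rho)$ everywhere. Multiply this by $\tau P^\flat$ and integrate. Using \eqref{AE} and \eqref{sep}, we get
\[
\tau\|P^\flat\|_2^2\le2\tau P(a)\Gamma^K+2g\eta\,\tau P(b_1)\le4g\eta\,\Gamma^{-1/20}.
\]
Together with \eqref{L1} and \eqref{v}, this gives $I_2\le C\Gamma^{-1/40}\sqrt{\eta A}=o(1)\eta$.

The third term is the one that determines the size of $\theta$. By \eqref{Q}, \eqref{v} and \eqref{par},
\[
I_3\le CQ\|\nabla\bv\|_\infty\le\frac{C\eta}{\sqrt\varepsilon}\cdot\frac{\kappa\sqrt\eta}{\theta^2}\le\Big(\frac C{\sqrt\varepsilon\,C_1^2}+o(1)\Big)\eta .
\]

For the fourth term, use $|\bu|\le U+(|\bu|-U)_+$ once more. By \eqref{v} and \eqref{sep},
\[
I_4\le C\sqrt Z\,\tau\big(\sqrt\eta\|\nabla\bv\|_\infty+U\|\nabla\bv\|_2\big)\le C\sqrt Z\Big(\frac\eta{\sqrt\varepsilon\,\theta g}+U\sqrt{\tau A}\Big)=o(1)\sqrt{Z\eta}.
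\]

It remains to bound the initial value. By \eqref{par}, $A\kappa\le(L^{-3/4}+L^3\Gamma^{-1/2})\eta$. So \eqref{t1} and \eqref{v} give $\mathcal E(t_1)\le(C\varepsilon+o(1))\eta$. Collecting the estimates and using Young's inequality, we obtain
\[
Z\le C\big(\varepsilon+\varepsilon^{-1/2}C_1^{-2}+o(1)\big)\eta .
\]

By \eqref{vinf}, $(|\bu|-\sqrt{P(a+\theta)})_+\le|\bu-\bv|$. Also $G_{a+\theta}\le G_{b_1}$. In view of \eqref{window}, the expression defining $\HH(a+\theta)$ at time $t_0$ is at most $2Z$. We choose first $\varepsilon$ small, then $C_1$ large, and then $\Gamma$ large, so that $2Z\le\eta/2$. These choices depend only on $\mu,\lambda,K$. Since $t_0$ was arbitrary, the lemma follows.
\end{proof}

Once $\HH$ is very small, it controls the density pointwise.

\begin{Lemma}\label{point}
If $1\le a\le\frac32$ and $\HH(a)\le e^{-L^2}$, then $\rho\le a+2L^{-3}$ on $\mathbb T^2\times[0,T]$.
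\end{Lemma}
\begin{proof}
Put $\eta=e^{-L^2}$, $b=a+L^{-3}$ and $\tau=1/P(b)$. Suppose that some particle has density greater than $b+L^{-3}$ at a time $t_0$. Since $\rho_0\le1$, there is a last earlier time $t_1$ at which its density equals $b$. Let $t'=\max\{t_1,t_0-\tau\}$ and $J=[t',t_0]$. By decreasing $t_0$ beforehand, we may assume that $t_0$ is the first time at which the density of this particle reaches $b+L^{-3}$.

Then $b\le\rho\le\rho(t_0)$ along the path during $J$, so both terms on the left of \eqref{imp} are nonnegative. If $t'=t_0-\tau$, the first is at least $1$. If $t'=t_1$, the second is at least $\nu L^{-3}/2$. Hence
\begin{align}\label{lower}
\int_JP\dd t+\nu\ln\frac{\rho(t_0)}{\rho(t')}\ge\min\{1,\nu L^{-3}/2\}.
\end{align}

Let $N=\exp(\Gamma^{K+1})$. Lemma \ref{hoff} and \eqref{AP}--\eqref{AE} give
\[
\sup_{t\le T}\|\nabla\bu\|_2^2+\int_J\|\nabla\bu\|_4^2\dd t\le N .
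\]
We apply Lemma \ref{impulse} with $h=N^{-2}$. This is allowed because $\ell^2\ge\tau\ge e^{-\Gamma^K}$. Note that $\ln(e/h)\le C\Gamma^{K+1}$. By \eqref{h2}, \eqref{h3} and \eqref{ubar},
\[
\|\bu\|_\infty\le C\Gamma^K\|\nabla\bu\|_2+CN^{-1}\|\nabla\bu\|_4,\qquad\|\bu\|_4\le C\Gamma\sqrt N .
\]
Since $\int_J\|\nabla\bu\|_2^2\dd t\le\eta$, we get $\int_J\|\bu\|_\infty^2\dd t\le C\Gamma^{2K}\eta$. Using \eqref{commineq} and \eqref{psih}, we deduce
\begin{gather*}
\int_J\|\CC\|_\infty\dd t\le C\Gamma^{3K+1}\eta,\qquad\frac L\ell\int_J\|\bu\|_\infty\dd t\le CL\Gamma^K\sqrt\eta,\\
\|\psi_h\|_\infty\le C\Gamma N^{-1/2},\qquad\eta\ln\frac{e\ell}h\le C\Gamma^{K+1}\eta .
\end{gather*}
As $\eta=\Gamma^{-L}$, the right side of \eqref{imp} is at most $C/\Gamma$. This contradicts \eqref{lower} for large $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $C_*=4C_1+1$, and define
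\[
\eta_j=2^{-j}E,\qquad\theta_j=\max\{C_1\sqrt{\eta_j}\,L^{-3/4},L^{-3}\},\qquad a_0=1,\qquad a_{j+1}=a_j+\theta_j .
\]
Let $n$ be the first index with $\eta_n\le e^{-L^2}$. Since $E\le L^2$, we have $n\le2L^2$. Therefore
\[
a_n+2L^{-3}\le1+4C_1\sqrt E\,L^{-3/4}+4L^{-1}\le1+C_*\sqrt E\,L^{-3/4}\le\tfrac32 .
\]
Starting from $\HH(1)\le E$, Lemma \ref{halving} gives $\HH(a_j)\le\eta_j$ for all $j\le n$. Lemma \ref{point} with $a=a_n$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}

In both proofs, $(\rho,\bu)$ is the maximal solution of Lemma \ref{local}, and $E_0=\int(\frac12\rho_0|\bu_0|^2+G(\rho_0))\dd\bx$.

\begin{proof}[Proof of Theorem \ref{thm1}]
For $R\ge\max\{\rho_*,\sup\rho_0\}$ define
\[
\rho^R(\bx,t)=R^{-1}\rho(\bx,Rt),\qquad\bu^R(\bx,t)=R\bu(\bx,Rt),\qquad P^R(s)=RP(Rs).
\]
Then $(\rho^R,\bu^R)$ solves \eqref{NS} on the same torus, with the same viscosities and with the pressure law $P^R$. The local exponent of $P^R$ is $\gamma^R(s)=\gamma(Rs)$, and its truncated potential at level $1$ satisfies $G_1^R(\rho^R)=RG_R(\rho)$.

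Put $\Gamma=\gamma(R)$, $L=\ln\Gamma$ and $K=2^k+2$. By \eqref{stiff}, there is a sequence $R\to\infty$ along which
\begin{align}\label{RL}
RL^{-3/2}\to0 .
\end{align}
We check the hypotheses of Proposition \ref{main} for large $R$ in this sequence.

By \eqref{stiff}, $(\ln\ln\gamma)'\le k/\rho$, so $\gamma(2R)\le\Gamma^{K-2}$. Thus on $[1,2]$,
\[
\Gamma\le\gamma^R\le\Gamma^{K-2},\qquad0\le(\gamma^R)'\le k2^kL\,\gamma^R\le\Gamma^{1/2}\gamma^R .
\]
Moreover, $\ln P(2R)\le\ln P(\rho_*)+\Gamma^{K-2}\ln(2R)$ and $\sup_{s\le2R}sP'(s)\le C+\Gamma^{K-2}P(2R)$. Since $R\le L^{3/2}$ and $P^R(1)\to\infty$, \eqref{AP} holds for large $R$.

The first three conditions in \eqref{AD} read $\rho_0\le R$, $\tilde\rho/R\ge\Gamma^{-1}$ and $R\|\nabla\bu_0\|_2\le\Gamma$. They also hold for large $R$.

Now let $[0,T]$ be any interval on which the rescaled solution exists and $\rho^R\le2$. By \eqref{energy} and \eqref{potineq} with $a=\max\{\rho_*,\tilde\rho\}$,
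\[
\int P^R(\rho^R)\dd\bx\le2R\big(P(a)+\Gamma^{K-2}E_0\big)\le\Gamma^K .
\]
The rescaling multiplies the kinetic energy, the potential energy and the total dissipation by $R$. So the second bound in \eqref{AE} holds with $E=1+C(\mu)RE_0$. By \eqref{RL}, $\sqrt E\,L^{-3/4}\to0$.

We can therefore fix $R$, independently of $T$, so that Proposition \ref{main} applies. It improves $\rho^R\le2$ to $\rho^R\le\frac32$ on $[0,T]$. By continuity, $\rho\le\frac32R$ on $[0,T^*)$, and Lemma \ref{cont} gives $T^*=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\Gamma=\gamma$ and $K=2$. Then \eqref{AP} holds for large $\gamma$. The first three conditions in \eqref{AD} follow from $\rho_0\le1$ and \eqref{gam}.

For this pressure, $\int G(\rho)\dd\bx=(\int\rho^\gamma\dd\bx-\tilde\rho^\gamma)/(\gamma-1)$. Since $\rho_0\le1$, we have $E_0\le\frac12K_0^2+\frac1{\gamma-1}$. Hence \eqref{energy} gives $\int P\dd\bx\le\gamma K_0^2+2\le\gamma^2$, and it gives the second bound in \eqref{AE} with $E=C(\mu)(1+K_0^2)$.

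If $C_0$ is large, \eqref{gam} ensures that $\gamma\ge\Gamma_0$ and $C_*\sqrt E(\ln\gamma)^{-3/4}\le\frac12$. Proposition \ref{main} and the same continuity argument give \eqref{cap} on $[0,T^*)$. Lemma \ref{cont} then gives $T^*=\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec5}

We now know that $\rho\le M$ for all time. In this section $c$ and $C$ may depend on the solution, but not on $t$. Recall that $\tilde\bu=0$. The energy decays by a standard Lyapunov argument, as in Fang--Zi--Zhang \cite{FZZ}.

\begin{Lemma}\label{decay}
For all $t\ge0$,
\[
\|\sqrt\rho\bu(t)\|_2^2+\|\rho(t)-\tilde\rho\|_2^2+\int_t^\infty\|\nabla\bu\|_2^2\dd s\le Ce^{-ct}.
\]
\end{Lemma}
\begin{proof}
On $[0,M]$, both $G(\rho)$ and $(P(\rho)-P(\tilde\rho))(\rho-\tilde\rho)$ are comparable to $(\rho-\tilde\rho)^2$. By \eqref{mean}, $\|\bu\|_4\le C\|\nabla\bu\|_2$. Test the momentum equation with $\boldsymbol\phi=\nabla\Delta^{-1}(\rho-\tilde\rho)$, noting that $\boldsymbol\phi_t=-\nabla\psi$. This gives
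\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\rho\bu\cdot\boldsymbol\phi\dd\bx&=\int\Big(\big(P-P(\tilde\rho)-\nu\divv\bu\big)(\rho-\tilde\rho)+\rho\bu\otimes\bu:\nabla\boldsymbol\phi-\rho\bu\cdot\nabla\psi\Big)\dd\bx\\
&\ge c\|\rho-\tilde\rho\|_2^2-C\|\nabla\bu\|_2^2 .
\end{align*}
For small $\delta>0$, the functional $\mathcal M=\int(\frac12\rho|\bu|^2+G(\rho)-\delta\rho\bu\cdot\boldsymbol\phi)\dd\bx$ is comparable to the energy. By \eqref{energy}, it satisfies $\mathcal M'+c\mathcal M\le0$. The bound on the dissipation follows by integrating \eqref{energy} from $t$ to $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $f(t)=\|F\|_\infty+|\bar P-P(\tilde\rho)|$. We have
\[
\|F\|_\infty\le C\|F\|_2^{1/3}\|\nabla F\|_4^{2/3},\qquad\|F\|_2+|\bar P-P(\tilde\rho)|\le C\big(\|\nabla\bu\|_2+\|\rho-\tilde\rho\|_2\big).
\]
Hence Lemma \ref{decay} and \eqref{unif} give $\int_t^{t+1}f\dd s\le Ce^{-ct}$.

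Along a particle path, $y=\ln(\rho/\tilde\rho)$ satisfies $\nu y'+P(\rho)-P(\tilde\rho)=-F+\bar P-P(\tilde\rho)$. Since $P(\rho)-P(\tilde\rho)$ has the sign of $y$,
\[
\nu|y|'+|P(\rho)-P(\tilde\rho)|\le f\qquad\text{for a.e. }t .
\]
As $f$ is integrable on $(0,\infty)$, $|y|$ is bounded uniformly over all paths and times. This is the lower bound on the density. It follows that $|P(\rho)-P(\tilde\rho)|\ge c|y|$, and Gronwall's inequality gives $\|\rho(t)-\tilde\rho\|_\infty\le Ce^{-ct}$.

Finally, the lower bound on $\rho$ and Lemma \ref{decay} show that $\|\bu\|_2$ decays exponentially. By \eqref{unif} and $\|\bu\|_\infty\le C\|\bu\|_2^{1/3}\|\bu\|_{W^{1,4}}^{2/3}$, so does $\|\bu\|_\infty$.
\end{proof}

\end{document}
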